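\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pdeg}{pardeg}

\title{Non-density of geometric local systems and almost laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

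\begin{document}

\begin{abstract}
H. Esnault and M. Kerz conjectured that local systems of geometric origin are Zariski dense in the character variety of a smooth complex variety. A. Landesman and D. Litt disproved this for very general curves in small rank. We show that density fails on every hyperbolic curve and in every rank $r\ge2$, except in finitely many ranks on the thrice-punctured sphere. It also fails on every smooth projective variety whose fundamental group virtually surjects onto a non-abelian free group. The main step plays the almost laws of the unitary group against the product formula.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EK}, H. Esnault and M. Kerz conjectured that the local systems occurring in the cohomology of families of varieties over $X$ are Zariski dense among all local systems on $X$. N. Budur and B. Wang made a closely related conjecture \cite{BW}. In rank one this is the density of torsion points in a torus. The first counterexamples are due to A. Landesman and D. Litt \cite{LL}: on an analytically very general pointed curve of genus $g$, a local system of geometric origin of rank less than $2\sqrt{g+1}$ has finite monodromy. Y. H. J. Lam \cite{Lam} then proved finiteness theorems in rank two, for curves of genus two and for four-punctured spheres with unipotent local monodromy. As far as we know, the problem remained open on every hyperbolic curve once the rank is large, and on curves over $\Qbar$ outside a few cases of rank two. Deligne's finiteness theorem \cite{Del} does not apply, because the field of traces is not fixed.

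Here we decide the problem for all curves and all ranks, apart from finitely many ranks on a single curve. We use the method by which L. Chen, S. Hurtado and H. Lee \cite{CHL} reproved Breuillard's height gap theorem \cite{Bre}: an \emph{almost law} produces an algebraic integer which is small at every unitary Galois conjugate of a representation.

\subsection{Definitions}

Let $X$ be a smooth connected quasi-projective complex variety and $\pi=\pi_1(X)$. The \emph{character variety}
$$M=M(X,r)=\Hom(\pi,\GL_r)/\!\!/\GL_r$$
is an affine variety over $\Q$ whose complex points are the conjugacy classes of semisimple representations. Its coordinate ring is generated by finitely many functions $t_1,\dots,t_\ell$ of the form $\rho\mapsto\Tr\rho(\gamma)$, and we use them to embed $M(\C)$ in $\C^\ell$. A point is \emph{unitary} if it is represented by a homomorphism to $\mathrm U(r)$.

A local system is \emph{of geometric origin}, or \emph{geometric}, if on a dense Zariski open set $U\subset X$ it is a subquotient of $\bigoplus_iR^if_*\C$ for a smooth projective morphism $f$ to $U$. A curve is \emph{hyperbolic} if its Euler characteristic is negative.

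\begin{theorem}\label{main}
There is an absolute constant $r_0$ with the following property. Let $X$ be a hyperbolic curve and $r\ge2$. If $X\cong\PP^1\setminus\{0,1,\infty\}$, assume $r\ge r_0$. Then the local systems of geometric origin are not Zariski dense in $M(X,r)$.
\end{theorem}

For projective $X$ we can treat all dimensions, and subvarieties of $M$ as well.

\begin{theorem}\label{sub}
Let $X$ be projective, and let $Z\subset M(X,r)_{\C}$ be an irreducible closed subvariety in which the geometric points are Zariski dense. Suppose that every Galois conjugate of $Z$ contains a unitary point, as happens if $Z$ contains a representation with finite image. Then every point of $Z$ has virtually abelian image.
\end{theorem}

\begin{corollary}\label{large}
If $X$ is projective and a subgroup of index $d$ in $\pi$ surjects onto the free group $\F_2$, then the geometric points are not Zariski dense in $M(X,r)$ for any $r\ge2d$.
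\end{corollary}

\begin{remark}
Density holds if $r=1$ or if the curve is not hyperbolic, since representations with finite image are then dense. It also holds on $\PP^1\setminus\{0,1,\infty\}$ for $r=2$, where irreducible local systems are rigid and the quasi-unipotent ones are geometric \cite{Kat}. The only cases on curves that we leave open are the ranks $3\le r<r_0$ on $\PP^1\setminus\{0,1,\infty\}$.
\end{remark}

\subsection{Idea of the proof of Theorem \ref{main}}

Suppose $X$ is a projective curve. Geometric points have algebraic integer coordinates, and all their Galois conjugates lie in one bounded set. Each conjugate is either unitary or has an unstable underlying holomorphic bundle. In the second case it lies in a fixed analytic set $A$ of dimension less than $\dim M$.

If $w$ is an almost law for $\mathrm U(r)$ and $a,b\in\pi$, then $f(\rho)=\Tr\rho(w(a,b))-r$ has modulus at most $1/2$ at the unitary conjugates. Since $A$ has small dimension, the box principle gives integer polynomials $P$ of degree $O(N)$ which are at most $e^{CN}$ on the bounded set and at most $e^{-LN}$ on its intersection with $A$. Here $C$ is a fixed integer and $L$ is as large as we like. Then $f^{2CN}P$ has modulus less than $1$ at every conjugate of every geometric point. Its values there are algebraic integers, so they vanish.

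In the actual proof we pass to a limit of the Galois orbits, which lets us argue locally on $M(\C)$. In genus zero the non-unitary conjugates need not be negligible, and two further arguments are required.

\subsection{Organization of the article}
Section \ref{back} collects what we need on variations of Hodge structure, parabolic bundles and almost laws. Section \ref{proof} proves the results above. Section \ref{rem} bounds the dimension of the closure of the geometric points in rank two and states the remaining question.

\subsection{Acknowledgements}
The use of almost laws with the product formula (Lemmas \ref{borel} and \ref{law}) is from \cite{CHL}. Testing the Galois conjugates of a geometric local system for unitarity through semistability is from \cite{LL}. Lemma \ref{prod} is the inequality behind Smyth's method \cite{Smy}, and Lemma \ref{thin} is an auxiliary polynomial construction in the tradition of Siegel and of Bombieri--Pila \cite{BP}. Lemma \ref{ell} is modelled on the ellipticity of simple curves in compact relative character varieties \cite{DT,TT}. Applying Zhang's theorem to eigenvalues, as in Case 2b, goes back to \cite{Bre}.

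\section{Background}\label{back}

\subsection{Variations of Hodge structure}

Let $(E_\rho,\nabla)$ be the flat holomorphic bundle of $\rho$. A (polarized complex) \emph{variation} on it consists of a flat Hermitian form $Q$ and a finite decreasing filtration by holomorphic subbundles with $\nabla F^p\subset F^{p-1}\otimes\Omega^1$, such that at each point
\begin{equation}\label{HR}
Q|_{F^p}\text{ is non-degenerate, and }(-1)^pQ>0\text{ on }F^p\cap(F^{p+1})^\perp .
\end{equation}
This is an open condition on the form and the flag. Changing the signs of $Q$ gives the Hodge metric, and $\nabla$ induces the Higgs field $\theta=\bigoplus\theta_p$, where $\theta_p\colon \mathrm{gr}^p\to\mathrm{gr}^{p-1}\otimes\Omega^1$. We call $\rho$ \emph{Hodge} if $E_\rho$ carries a variation. If $\rho$ is irreducible, the non-zero $\mathrm{gr}^p$ are consecutive, and we index them within $0\le p<r$.

\begin{proposition}\label{geom}
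A geometric $\rho$ is semisimple, its irreducible summands are Hodge, and the eigenvalues of each $\rho(\gamma)$ are algebraic integers. Its Galois conjugates are geometric. If $X$ is a curve, the eigenvalues of the monodromy at the punctures are roots of unity.
\end{proposition}

These facts are standard. The local system $R^if_*\C$ has a $\Z$-structure and is semisimple, and its irreducible summands carry variations \cite[1.13]{Del}. A variation extends wherever its local system does \cite[\S9]{Gri}. The last assertion is the monodromy theorem.

The next lemma is the boundedness used in \cite{Del}. We include the proof to record the dependence on $r$.

\begin{lemma}\label{bound}
Let $X$ be a hyperbolic curve and $\gamma\in\pi$. There is a constant $C_\gamma$ such that every irreducible Hodge $\rho$ of any rank $r$ satisfies $\log\|\rho(\gamma)\|\le C_\gamma r^{3/2}$, for the Hodge norm at the base point.
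\end{lemma}

\begin{proof}
Write $\theta=\xi\,dz$ locally and use Hilbert--Schmidt norms. Where $\xi\ne0$, the curvature formula for the Hodge metric gives
$$\partial_z\partial_{\bar z}\log\|\xi\|^2\ge\|[\xi,\xi^*]\|^2/\|\xi\|^2,$$
see \cite[\S2]{Sim90}. Let $H$ act by $p$ on $\mathrm{gr}^p$. Then $[H,\xi]=-\xi$, so
$$\|\xi\|^2=|\Tr(H[\xi,\xi^*])|\le r^{3/2}\|[\xi,\xi^*]\|.$$
Thus $\|\xi\|^2|dz|^2$ has curvature at most $-2r^{-3}$. By the Ahlfors--Schwarz lemma, $\theta$ has norm $O(r^{3/2})$ in the hyperbolic metric. Since $\nabla$ differs from a unitary connection by $\theta+\theta^*$, it remains to integrate along $\gamma$.
\end{proof}

By the Lefschetz theorem, any $X$ of positive dimension contains a smooth curve whose fundamental group surjects onto $\pi$. Deleting points makes this curve hyperbolic. So \emph{the geometric points form a bounded subset of $M(\C)$}.

On a projective curve, Griffiths' curvature formula \cite{Gri} expresses $\deg F^p$ as a positive multiple of $\int\|\theta_p\|^2$. If $\theta=0$, the Hodge metric is flat. Hence
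\begin{equation}\label{pos}
\deg F^p\ge0\text{ for all }p,\quad\text{and some }\deg F^p>0\text{ if $\rho$ is not unitary.}
\end{equation}

\begin{lemma}\label{theta}
Let $X$ be projective and let $\rho_0\in M(\C)$ be unitary. There is a closed analytic set $A\subset M(\C)$ which contains every non-unitary Hodge point and does not contain $\rho_0$.
\end{lemma}

\begin{proof}
By restricting to a smooth projective curve whose fundamental group surjects onto $\pi$, we may assume that $X$ is a curve. The bundle $E_{\rho_0}$ is semistable of degree zero. By Faltings' criterion \cite[Theorem I.2]{Fal}, there is a bundle $V\neq0$ with $H^0(E_{\rho_0}\otimes V)=H^1(E_{\rho_0}\otimes V)=0$. In particular $\chi(V)=0$.

By Grauert's semicontinuity theorem,
$$\Sigma=\{\rho\in\Hom(\pi,\GL_r(\C)):H^0(E_\rho\otimes V)\ne0\}$$
is closed analytic. It is invariant under conjugation, so its image $A$ in $M(\C)$ is closed analytic \cite{Sno}. A closed invariant set contains the semisimplifications of its points, so $\rho_0\notin A$. If $\rho$ is Hodge and not unitary, then \eqref{pos} gives a subbundle $F\subset E_\rho$ with $\chi(F\otimes V)=\operatorname{rk}V\cdot\deg F>0$. Therefore $\rho\in\Sigma$.
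\end{proof}

\begin{theorem}[\cite{Hit,Fuj,Sim92}]\label{analytic}
On a projective curve of genus at least two, the irreducible Hodge points form a closed real analytic submanifold of the irreducible locus of $M(\C)$, with components of varying dimension.
\end{theorem}

Indeed, they are the fixed points of a circle action by isometries of the hyperk\"ahler metric, which is real analytic.

\subsection{Parabolic bundles}\label{par}

Let $X=\Xbar\setminus\{p_1,\dots,p_n\}$ be a hyperbolic curve of genus $g$ with $n\ge1$, let $c_i$ be standard loops around the $p_i$, and let $r\ge 2$. The group $\pi$ is free, so $M_\C$ is irreducible. Let $M^\circ\subset M(\C)$ be the Zariski open set where
\begin{itemize}
\item each $\rho(c_i)$ has $r$ distinct eigenvalues, none equal to $1$, and
\item for $0<s<r$, no product formed by taking $s$ of the eigenvalues of each $\rho(c_i)$ equals $1$.
\end{itemize}
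Every such collection of eigenvalues with total product $1$ occurs. For $g\ge1$ this holds because each element of $\SL_r(\C)$ is a commutator. For $g=0$ it follows from \cite{Sou}: a non-scalar invertible matrix is a product of two matrices with any prescribed eigenvalues compatible with its determinant. Points of $M^\circ$ are irreducible. So $M^\circ$ is a manifold which locally carries a holomorphic family of representations.

\begin{theorem}[\cite{HLR}]\label{conn}
The points of $M^\circ$ with given eigenvalues at all the punctures form a connected set.
\end{theorem}

Let $\widetilde M\to M^\circ$ be the covering that records an ordering of the eigenvalues of each $\rho(c_i)$, together with \emph{exponents} $a_{ij}\in\C$ such that these eigenvalues are $\exp(-2\pi\sqrt{-1}\,a_{ij})$. Fix $i$ and drop it from the notation. Let $z$ be a coordinate at the puncture and $v_1,\dots,v_r$ a multivalued flat frame of eigenvectors. The single-valued frames $e_j=z^{a_j}v_j$ extend $E_\rho$ to a bundle $\Ebar$ on $\Xbar$, of degree $-\sum a_{ij}$, which varies holomorphically on $\widetilde M$. Its fibre at the puncture has the flag $\Ebar_j=\langle e_j,\dots,e_r\rangle$.

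The \emph{jump set} $J_i(F)$ of a subbundle $F$ consists of the $j$ with $F\cap\Ebar_j\ne F\cap\Ebar_{j+1}$ at $p_i$. Given \emph{weights} $0<\alpha_{i1}<\dots<\alpha_{ir}<1$ with total sum $-\deg\Ebar$, put
$$\pdeg_\alpha F=\deg F+\sum_i\sum_{j\in J_i(F)}\alpha_{ij}.$$
A bundle with flags is \emph{$\alpha$-unstable} if $\pdeg_\alpha F>0$ for some $F$. This is a Zariski closed condition in algebraic families \cite{MS}. It is therefore a closed analytic condition in holomorphic families, which are locally pulled back from flag bundles over Quot schemes.

If the local eigenvalues of $x\in M^\circ$ have modulus one, there is a unique choice of increasing exponents in $(0,1)$. We call these \emph{the weights of $x$}. For such weights $\alpha$, the definition of $M^\circ$ gives $\pdeg_\alpha F\notin\Z$ whenever $0<\operatorname{rk}F<r$. The Mehta--Seshadri theorem \cite{MS,Biq} then says that a bundle with flags, of degree $-\sum\alpha_{ij}$, is not $\alpha$-unstable if and only if it comes from a unitary representation with weights $\alpha$.

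Near a puncture, a subbundle $F$ with jump set $J$ has a unique frame $s_j=e_j+\sum_{l\notin J}u_{jl}(z)e_l$, $j\in J$, and $u_{jl}(0)=0$ for $l<j$. When the exponents are the weights,
\begin{equation}\label{frame}
z^{-\alpha_j}s_j=v_j+\sum_{l\notin J}u_{jl}(z)z^{\alpha_l-\alpha_j}v_l\longrightarrow v_j\qquad(z\to0).
\end{equation}

\begin{lemma}\label{parpos}
Let $x\in M^\circ$ be geometric, with weights $\alpha$. Its Hodge filtration extends to subbundles of $\Ebar$ with $\pdeg_\alpha F^p\ge0$, and some inequality is strict if $x$ is not unitary. At each puncture the flag $\langle v_j:j\in J(F^p)\rangle$ satisfies \eqref{HR}.
\end{lemma}

\begin{proof}
The local monodromies have finite order. By Selberg's lemma they become trivial on a finite Galois cover of $X$. The variation extends to the smooth compactification $Y$ of this cover. Hence $F^p$ is meromorphic in the frames $e_j$ and extends to a subbundle of $\Ebar$. By \eqref{frame}, the sections $z^{-\alpha_j}s_j$ frame the extension of $F^p$ to $Y$. This gives the last assertion, and shows that the extension has degree $[Y:\Xbar]\pdeg_\alpha F^p$. Now apply \eqref{pos} on $Y$.
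\end{proof}

\subsection{Almost laws}

\begin{theorem}[Thom \cite{Tho}]\label{thom}
For all $r$ and $\epsilon>0$ there is a word $w\ne1$ in $\F_2$ with $\|w(A,B)-I\|<\epsilon$ for all $A,B\in\mathrm U(r)$.
\end{theorem}

\begin{lemma}[\cite{CHL}]\label{borel}
Let $w\ne1$ and let $\rho$ be semisimple of rank $r$. If $\Tr\rho(w(a,b))=r$ for all $a,b\in\pi$, then $\rho(\pi)$ is virtually abelian.
\end{lemma}

\begin{proof}
The identity persists on the Zariski closure $G$ of $\rho(\pi)$, which is reductive. The word map of $w$ is dominant on the semisimple group $[G^0,G^0]$ by \cite{Bor}. So the trace is constant on that group, which is therefore trivial.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sub}}\label{proof}

Let $Z\subset M_\C$ be an irreducible closed subvariety of dimension $m$ in which the geometric points are dense. Then $Z$ is defined over $\Qbar$, and the union $W$ of its Galois conjugates is irreducible over $\Q$. There are countably many proper closed $\Q$-subvarieties of $W$. We can therefore choose geometric points $x_k\in Z$ such that each of these subvarieties contains $x_k$ for only finitely many $k$.

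Let $\nu_k$ be the uniform probability measure on the Galois orbit of $x_k$. These measures live on a fixed compact set, so after passing to a subsequence they converge weakly to a probability measure $\nu$ on $W(\C)$. Every point of $\supp\nu$ is a limit of geometric points of $W$.

\begin{lemma}\label{prod}
Suppose $f\in\Q[M]$ takes algebraic integer values at geometric points and does not vanish identically on $W$. Then $\int\log|f|\,d\nu\ge0$.
\end{lemma}

\begin{proof}
For large $k$ the norm of $f(x_k)$ is a non-zero integer, so $\int\log|f|\,d\nu_k\ge0$. For $c>0$ the continuous function $\log\max(|f|,c)$ therefore has non-negative integral against $\nu$. Let $c$ decrease to $0$.
\end{proof}

\begin{lemma}\label{thin}
The measure $\nu$ vanishes on every locally closed complex analytic subset of $\C^\ell$ of dimension less than $m$, and on every real analytic submanifold of real dimension less than $m$.
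\end{lemma}

\begin{proof}
Let $D$ be the closed unit disc. Each of these sets is covered by countably many sets $T=\varphi(\frac12D^e)$, where $e<m$ and $\varphi$ is a holomorphic map to $\C^\ell$ defined near $D^e$. In the real case, $\varphi$ is obtained by complexifying a parametrization. We show that $\nu(T)=0$.

We may assume that $t_1,\dots,t_m$ are algebraically independent on $W$. Consider $P\in\Z[t_1,\dots,t_m]$ with all partial degrees less than $N$ and coefficients of modulus at most $2^N$. There is $C>0$, independent of $N$ and $P$, such that $|P|\le\exp(CN)$ on $\supp\nu\cup\varphi(D^e)$. By Cauchy's estimate the Taylor coefficients of $P\circ\varphi$ at $0$ obey the same bound.

Fix an integer $L\ge1$, and record to precision $2^{-LN}$ the $(LN)^e$ Taylor coefficients whose indices are all less than $LN$. There are $\exp(O_L(N^{e+1}))$ possible records. There are more than $2^{N^{m+1}}$ polynomials with coefficients in $\{0,\dots,2^N\}$. Since $e<m$, two of them have the same record when $N$ is large. For their difference $P\ne0$, the recorded coefficients have modulus at most $2^{-LN}$. Summing the Taylor series on $\frac12D^e$ gives
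$$|P|\le(e+1)2^e\exp(CN)\,2^{-LN}\quad\text{on }T.$$
By Lemma \ref{prod},
$$0\le\int\log|P|\,d\nu\le CN+\log\big((e+1)2^e\big)-\nu(T)LN\log2 .$$
Letting $N\to\infty$ gives $\nu(T)\le C/(L\log2)$, and $L$ was arbitrary.
\end{proof}

\begin{lemma}\label{law}
If $\nu$-almost every point is unitary, then every point of $Z$ has virtually abelian image.
\end{lemma}

\begin{proof}
Take $w$ from Theorem \ref{thom} with $\epsilon=1/(2r)$. For $a,b\in\pi$, the function $f(\rho)=\Tr\rho(w(a,b))-r$ satisfies $|f|\le1/2$ at unitary points. So $\int\log|f|\,d\nu<0$, and $f$ vanishes on $W$ by Lemma \ref{prod}. This holds for all $a,b$, so Lemma \ref{borel} applies to every point of $Z$.
\end{proof}

\subsection{Case 1: $X$ is projective}

\begin{proof}[Proof of Theorem \ref{sub}]
Let $Z'$ be a Galois conjugate of $Z$, and apply Lemma \ref{theta} to a unitary point of $Z'$. The resulting set $A\cap Z'$ is a proper closed analytic subset of the irreducible variety $Z'$. It has dimension less than $m$, so it is $\nu$-null by Lemma \ref{thin}. These finitely many sets, together with the compact set of unitary points, form a closed set containing all geometric points of $W$. This closed set contains $\supp\nu$. Hence $\nu$-almost every point is unitary, and Lemma \ref{law} concludes the proof.
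\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
Pull back the representations $\F_2\to\GL_2(\C)$ to the subgroup of index $d$, induce them to $\pi$, and add a trivial summand of rank $r-2d$. This family is irreducible, so its image lies in one irreducible component $Z$ of $M_\C$. It contains a point with finite image and a point whose image is not virtually abelian. By Theorem \ref{sub}, the geometric points are not dense in $Z$, hence not dense in $M$.
\end{proof}

Taking $d=1$ proves Theorem \ref{main} for projective curves.

\subsection{Case 2: $X$ is a curve with punctures}

We use the notation of \S\ref{par}. Suppose that the geometric points are dense in $M$, and construct $\nu$ with $Z=M_\C$. By Lemma \ref{thin}, proper subvarieties are $\nu$-null, so $\nu(M^\circ)=1$. On $\supp\nu$ all local eigenvalues have modulus one.

\begin{lemma}\label{chamber}
For $\nu$-almost every $x\in M^\circ$ the following holds: if some unitary representation has the same weights as $x$, then $x$ is unitary.
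\end{lemma}

\begin{proof}
Let $x_0\in\supp\nu\cap M^\circ$ have the same weights $\alpha$ as a unitary point $y$. Lift both points to $\widetilde M$ with exponents $\alpha$. By Theorem \ref{conn} the lifts lie in one connected component of $\widetilde M$. The $\alpha$-unstable points of this component form a closed analytic set $A$, which misses $y$. Therefore $\dim A<m$.

Identify a small ball $\Delta$ around $x_0$ with its lift. Let $x\in\Delta$ be geometric and not unitary. Its exponents are its weights $\alpha'$, and Lemma \ref{parpos} gives a proper subbundle $F$ with $\pdeg_{\alpha'}F>0$. The possible values of $\pdeg_\alpha F$ lie in finitely many non-zero classes modulo $\Z$, so they are bounded away from $0$. If $\Delta$ is small enough, it follows that $\pdeg_\alpha F>0$, that is, $x\in A$.

Passing to limits, every point of $\supp\nu\cap\Delta$ is unitary or lies in $A$. By Lemma \ref{thin}, $\nu(A\cap\Delta)=0$. Countably many such balls cover all the points $x_0$.
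\end{proof}

\subsubsection{Case 2a: $g\ge1$}
Every element of $\mathrm{SU}(r)$ is a commutator in $\mathrm{SU}(r)$. So all weights that occur are weights of a unitary representation. By Lemma \ref{chamber}, $\nu$-almost every point is unitary. By Lemma \ref{law}, every semisimple representation of $\pi$ of rank $r$ has virtually abelian image. This is false, since $\pi$ is a non-abelian free group and $r\ge2$.

\subsubsection{Case 2b: $g=0$ and $n\ge4$}

\begin{lemma}\label{ell}
Let $\gamma$ be a simple closed curve with at least two punctures on each side. For $\nu$-almost every $\rho$, all eigenvalues of $\rho(\gamma)$ have modulus one.
\end{lemma}

\begin{proof}
Write $\pi=\Gamma_1*_{\langle\gamma\rangle}\Gamma_2$. Each $\Gamma_i$ is a free factor of $\pi$ of rank at least two. On a non-empty Zariski open set $M^\gamma\subset M^\circ$, both $\rho(\Gamma_i)$ are Zariski dense in $\mathrm{PGL}_r$. Indeed, by Jordan's theorem it suffices that they act irreducibly on $\mathfrak{sl}_r$ and that suitable fixed powers of two generators have a non-scalar commutator.

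Let $\Delta\subset M^\gamma$ be a small ball around a point of $\supp\nu$, lifted to $\widetilde M$ using the weights of that point. As before, it suffices to find a proper closed analytic set $A\subset\Delta$ such that the conclusion holds at all geometric points of $\Delta\setminus A$.

\emph{Step 1: the set $A$.} The \emph{type} of a filtration of $\Ebar$ by subbundles is the list of their ranks, degrees and jump sets. For geometric points of $\Delta$ we have $\deg F^p\ge-rn$ by Lemma \ref{parpos}, and degrees of subbundles are bounded above over $\Delta$. So only finitely many types $\tau$ of Hodge filtration occur.

Let $S_\tau$ be the set of pairs $(x,F^\bullet)$, where $x\in\Delta$ and $F^\bullet$ is a filtration of type $\tau$ with $\nabla F^p\subset F^{p-1}\otimes\Omega^1$ on $X$. It is the difference of two closed analytic subsets of a product of relative Quot spaces. Hence it is open in its closure, which is analytic and proper over $\Delta$. By generic flatness \cite{Fri} and Remmert's proper mapping theorem, this closure is flat over the complement of a proper closed analytic set $A_\tau\subset\Delta$. Flat maps are open. Put $A=\bigcup_\tau A_\tau$; then each $S_\tau\to\Delta$ is open over $\Delta\setminus A$.

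\emph{Step 2: twisting.} Let $\rho\in\Delta\setminus A$ be geometric, with variation $(Q,F^\bullet)$ of type $\tau$. Write $\C^r=V_+\oplus V_0\oplus V_-$, grouping the generalized eigenspaces of $\rho(\gamma)$ according as the eigenvalue has modulus $>1$, $=1$ or $<1$. Suppose $V_0\ne\C^r$. Since $\rho(\gamma)$ preserves $Q$, the spaces $V_\pm$ are non-zero, isotropic and orthogonal to $V_0$.

For $t\in\R$, let $h_t$ act on the three summands by $\exp(t)$, $1$ and $\exp(-t)$. It preserves $Q$ and commutes with $\rho(\gamma)$. Define $\rho_t$ to be $\rho$ on $\Gamma_1$ and $h_t\rho h_t^{-1}$ on $\Gamma_2$. Then $\rho_t$ preserves $Q$ and has the same weights as $\rho$.

By Step 1, for small $t$ there are points $(\rho_t,F_t^\bullet)\in S_\tau$ tending to $(\rho,F^\bullet)$ as $t\to0$. The functions $u_{jl}$ belonging to $F_t^p$ are uniformly bounded near each puncture, and the jump sets are constant. So the convergence in \eqref{frame} is uniform in $t$. By the last assertion of Lemma \ref{parpos}, $F_t^\bullet$ satisfies \eqref{HR} on a fixed neighbourhood of the punctures for small $t$. On the remaining compact set it does so by continuity. Thus $\rho_t$ is Hodge for small $t$.

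\emph{Step 3: continuation.} Let $Y$ be the cover in the proof of Lemma \ref{parpos}, and let $\pi'\subset\pi$ be the corresponding subgroup of finite index. Every $\rho_t|_{\pi'}$ factors through $\pi_1(Y)$. Both groups $\rho(\Gamma_i\cap\pi')$ span the matrix algebra, so every $\rho_t|_{\pi'}$ is irreducible, and $Y$ has genus at least two. The real analytic path $\rho_t|_{\pi'}$ is Hodge on $Y$ for small $t$. By Theorem \ref{analytic} it is Hodge for all $t\in\R$.

By Lemma \ref{bound}, $\Tr(\rho(a)h_t\rho(b)h_t^{-1})$ is bounded in $t$ for all $a\in\Gamma_1\cap\pi'$ and $b\in\Gamma_2\cap\pi'$. By linearity, $h_tBh_t^{-1}$ is bounded for every matrix $B$. This is false, since $V_\pm\ne0$.
\end{proof}

For $1\le i\le m+1$, let $\gamma_i=c_1(c_2c_3)^ic_2(c_2c_3)^{-i}$. These are images of $c_1c_2$ under powers of a Dehn twist, so Lemma \ref{ell} applies to them. An eigenvalue of $x_k(\gamma_i)$ is an algebraic integer. Its logarithmic Weil height is at most the integral against $\nu_k$ of $\log^+$ of the spectral radius of $\rho(\gamma_i)$. This function is continuous and vanishes $\nu$-almost everywhere, so the heights tend to $0$.

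Choose an irreducible variety $M'$ over $\Qbar$, finite and surjective over $M$, on which all eigenvalues of all $\rho(\gamma_i)$ are regular functions. They define a map $\Lambda\colon M'\to\mathbb G_{\mathrm m}^{r(m+1)}$. Lift the $x_k$ to $M'$. Every tail of the lifted sequence is Zariski dense. Zhang's theorem \cite{Zha} states that an irreducible subvariety of a torus in which the points of height less than $\epsilon$ are dense for every $\epsilon>0$ is a torsion translate of a subtorus. It applies to the closure of $\Lambda(M')$. So the vectors $\log|\Lambda(x)|$, for $x\in M'(\C)$, lie in a real vector space of dimension at most $m$.

Since $n\ge4$, the elements $c_1,c_2,c_2c_3$ are part of a free basis of $\pi$. For $b,u>0$, send them to
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\0&u\end{pmatrix},$$
send the other basis elements to the identity, and add a trivial summand of rank $r-2$. The $2\times2$ block of $\gamma_i$ has determinant $1$ and trace $2+bu^i$. Let $\psi_i(b,u)$ be the logarithm of its larger eigenvalue.

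The vector $\psi=(\psi_1,\dots,\psi_{m+1})$ is always one of finitely many coordinate projections of some $\log|\Lambda(x)|$. So it stays in a finite union of subspaces of dimension at most $m$. It is real analytic on a connected domain, so it stays in one of them. However, for $0\le j\le m$,
$$\lim_{u\to\infty}\frac{\psi(u^{-j},u)}{\log u}=\big(\max(i-j,0)\big)_{1\le i\le m+1},$$
and these $m+1$ vectors are linearly independent. This is a contradiction.

\subsubsection{Case 2c: $g=0$ and $n=3$}
Here we show that the non-unitary points have exponentially small mass in $r$. We then replace the almost law by an explicit function of small degree. Implied constants below are absolute.

Under $\nu$, the local eigenvalues are distributed, up to order, by Haar measure on the connected torus $\{\lambda\in(S^1)^{3r}:\prod\lambda_{ij}=1\}$. Indeed, a non-trivial character of this torus, evaluated on the eigenvalues of $x_k$, is a root of unity. Its order tends to infinity, since bounding the order confines $x_k$ to a proper subvariety. So its Galois average tends to $0$. In particular, the weights at each puncture are distributed as $r$ independent uniform points of $(0,1)$ put in increasing order.

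Let $\Omega$ be the set of points of $\supp\nu\cap M^\circ$ whose weights satisfy $|\alpha_{ij}-j/r|\le1/13$ for all $i,j$. The Dvoretzky--Kiefer--Wolfowitz inequality gives
$$\eta:=1-\nu(\Omega)=O\big(\exp(-2r/169)\big).$$

\begin{lemma}\label{central}
$\nu$-almost every point of $\Omega$ is unitary.
\end{lemma}

\begin{proof}
Let $\alpha$ be the weights of a point of $\Omega$. By Lemma \ref{chamber} and the Mehta--Seshadri theorem, it suffices to find a bundle with flags which is not $\alpha$-unstable. Let $E$ be the bundle on $\PP^1$ of rank $r$ and degree $-\sum\alpha_{ij}$ with $H^1(\operatorname{End}E)=0$, and take very general flags at the three punctures.

For a subbundle $F$ of rank $0<s<r$, the space $H^1(\mathcal Hom(F,E/F))$ is a quotient of $H^1(\operatorname{End}E)$, so it vanishes. The subbundles of that rank and degree therefore form a variety of dimension
$$\delta=s(r-s)+s\deg E-r\deg F.$$
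For fixed $F$, the flags giving jump set $J$ have codimension $c(J)=\sum_{j\in J}j-s(s+1)/2$. Since our flags are very general, $\sum_ic(J_i)\le\delta$, where $J_i=J_i(F)$. Moreover
$$\sum_{j\in J,\ l\notin J}\frac{j-l}{r}=c(J)-\frac{s(r-s)}2 .$$
Using $\pdeg_\alpha E=0$, we obtain
\begin{align*}
r\pdeg_\alpha F&=s(r-s)-\delta+\sum_{i=1}^3\ \sum_{j\in J_i,\ l\notin J_i}(\alpha_{ij}-\alpha_{il})\\
&\le s(r-s)\Big(1-\frac32+\frac6{13}\Big)<0.\qedhere
\end{align*}
\end{proof}

Let $\lambda_{ij}$ be the eigenvalues of $\rho(c_i)$, and put
$$P_{ij}=\prod_{l\ne j}(\rho(c_i)-\lambda_{il}),\qquad f=\prod_{j,l=1}^r\Tr(P_{1j}P_{2l}),\qquad \mathcal D=\prod_{i=1}^2\prod_{j\ne l}(\lambda_{ij}-\lambda_{il}).$$
By symmetry in the eigenvalues, $f\in\Q[M]$. It takes algebraic integer values at geometric points. It is non-zero when the two eigenbases are in general position. So Lemma \ref{prod} applies to $f$.

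At a unitary point of $M^\circ$ we have $f=\mathcal D^r\prod_{j,l}|\langle v_{1j},v_{2l}\rangle|^2$, where the $v_{ij}$ are orthonormal eigenbases. The $r^2$ factors in this product sum to $r$, so
$$\log|f|\le r\log|\mathcal D|-r^2\log r .$$
On all of $\supp\nu\cap M^\circ$, Lemma \ref{bound} and continuity give $\log|f|\le O(r^{9/2})$.

Each $\log|\lambda_{ij}-\lambda_{il}|$ has Haar integral $0$ and bounded $L^2$ norm. Thus $\int\log|\mathcal D|\,d\nu=0$, and Cauchy--Schwarz on the complement of $\Omega$ gives $\int_\Omega\log|\mathcal D|\,d\nu=O(r^2\sqrt\eta)$. Altogether,
$$0\le\int\log|f|\,d\nu\le-(1-\eta)r^2\log r+O(r^3\sqrt\eta)+O(r^{9/2}\eta).$$
This is false once $r$ is at least an absolute constant $r_0$. The proof of Theorem \ref{main} is complete.\qed

\section{Remarks about the closure of the geometric points}\label{rem}

The hypothesis on unitary points in Theorem \ref{sub} cannot be dropped. If $V$ is a geometric local system on a projective curve and its image is not virtually abelian, then the twists of $V$ by rank one local systems form a subvariety with dense geometric points. Less obvious infinite families exist on four-punctured spheres \cite{LamL}. One may therefore ask how large the closure of the geometric points can be. In rank two the same method gives a bound.

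\begin{proposition}
Let $X$ be a projective curve of genus $g\ge2$. In the $\SL_2$-character variety, which has dimension $6g-6$, the geometric points whose image is not virtually abelian have Zariski closure of dimension at most $4g-8$.
\end{proposition}

\begin{proof}
Suppose the closure has a component $Z$ of dimension $m>4g-8$, and construct $\nu$ as in Section \ref{proof}. A non-unitary Hodge point with trivial determinant is irreducible. It corresponds to a line bundle $L$ with $1\le\deg L\le g-1$ and a non-zero Higgs field $L\to L^{-1}\otimes\Omega^1$, up to scale. These points form finite covers of the symmetric powers $\operatorname{Sym}^{2g-2-2\deg L}X$, see \cite{Hit}. By Theorem \ref{analytic} they form compact real analytic submanifolds of real dimension at most $4g-8$, which are $\nu$-null by Lemma \ref{thin}. So $\nu$-almost every point is unitary, and Lemma \ref{law} contradicts the choice of $Z$.
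\end{proof}

For $g=2$ this recovers the finiteness on each curve proved in \cite{Lam}.

The thrice-punctured sphere has no essential simple closed curve, so the argument of Case 2b is unavailable there. The estimates of Case 2c need $r$ to be large. This leaves the following.

\begin{question}
Is $r=2$ the only rank greater than one in which the geometric local systems on $\PP^1\setminus\{0,1,\infty\}$ are Zariski dense?
\end{question}

\begin{thebibliography}{LamL}

\bibitem[Biq]{Biq} O. Biquard, \emph{Fibr\'es paraboliques stables et connexions singuli\`eres plates}, Bull. Soc. Math. France 119 (1991).

\bibitem[BP]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[Bor]{Bor} A. Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983).

\bibitem[Bre]{Bre} E. Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\Qbar)$ and nonamenable subgroups}, Ann. of Math. 174 (2011).

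\bibitem[BW]{BW} N. Budur and B. Wang, \emph{Absolute sets and the decomposition theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[CHL]{CHL} L. Chen, S. Hurtado and H. Lee, \emph{A height gap in $\GL_d(\Qbar)$ and almost laws}, Groups Geom. Dyn. 19 (2025).

\bibitem[Del]{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

\bibitem[DT]{DT} B. Deroin and N. Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[EK]{EK} H. Esnault and M. Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. 257 (2023).

\bibitem[Fal]{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[Fri]{Fri} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967).

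\bibitem[Fuj]{Fuj} A. Fujiki, \emph{Hyperk\"ahler structure on the moduli space of flat bundles}, in Prospects in complex geometry, Lecture Notes in Math. 1468 (1991).

\bibitem[Gri]{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).

\bibitem[HLR]{HLR} T. Hausel, E. Letellier and F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties II}, Adv. Math. 234 (2013).

\bibitem[Hit]{Hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[Kat]{Kat} N. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139 (1996).

\bibitem[Lam]{Lam} Y. H. J. Lam, \emph{Motivic local systems on curves and Maeda's conjecture}, preprint (2022).

\bibitem[LamL]{LamL} Y. H. J. Lam and D. Litt, \emph{Geometric local systems on the projective line minus four points}, preprint (2023).

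\bibitem[LL]{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).

\bibitem[MS]{MS} V. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).

\bibitem[Sim1]{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Sim2]{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Smy]{Smy} C. Smyth, \emph{Totally positive algebraic integers of small trace}, Ann. Inst. Fourier 34 (1984).

\bibitem[Sno]{Sno} D. Snow, \emph{Reductive group actions on Stein spaces}, Math. Ann. 259 (1982).

\bibitem[Sou]{Sou} A. R. Sourour, \emph{A factorization theorem for matrices}, Linear Multilinear Algebra 19 (1986).

\bibitem[TT]{TT} N. Tholozan and J. Toulisse, \emph{Compact connected components in relative character varieties of punctured spheres}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).

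\bibitem[Tho]{Tho} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013).

\bibitem[Zha]{Zha} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
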